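\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\hh}{\mathfrak{h}}

\title[From amoebas to glasses]{From amoebas to glasses:\\ domino tilings with random weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  For every periodic weighting of domino tilings, the surface tension
  $\sigma$ satisfies $\det\nabla^2\sigma=\pi^2$ at all but finitely
  many slopes. We show that, for random weights, the excess
  $\det\nabla^2\sigma-\pi^2$ behaves as a spectral density. The entropy
  $\hh$ of a stationary ergodic field of face weights obeys the
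  Szeg\H{o}-type inequality
  $\hh\leq1+\int\log(\det\nabla^2\sigma-\pi^2)$, and the bound is
  attained on large tori. It follows that, for independent energies
  with any common law of finite variance and entropy, the excess is
  positive at almost every slope and at every temperature, and we
  determine its order of magnitude. This proves the prediction that
  disordered dominos are always stiffer than the Cardy--Ostlund glass
  threshold. At zero temperature we find that the ground state energy
  has positive curvature at almost every slope, and that domain wall
  energies are of order one. The main tool is an exact formula for the
  volume of the set of weights whose amoeba has holes of given areas.
\end{abstract}

\maketitle

\section{Introduction}

Attach a weight $\nu_e>0$ to each possible position $e$ of a domino on
the square lattice, and give to a tiling the product of the weights of
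its dominos. For some weightings the sum over all tilings factorizes.
This happens for the Aztec diamond counted by flips \cite{EKLP}, and
more generally for the steep tilings of Bouttier, Chapuy and Corteel
\cite{BCC}, which carry one free parameter per diagonal. The last
question raised in \cite{BCC} concerns more elaborate weighting
schemes, which produce new limit shapes. For doubly periodic weights
there is now a rich theory, see e.g.\ \cite{KOS,KO2,BB}. Its central
object is the \emph{surface tension} $\sigma(s)$, the free energy per
unit area of the tilings whose height function has slope $s$. Kenyon,
Okounkov and Sheffield \cite{KOS} discovered that, whatever the periodic
weights,
\begin{equation}
  \label{eq:KOS}
  \det\nabla^2\sigma=\pi^2
\end{equation}
at all but finitely many slopes. In other words, the \emph{stiffness}
$\kappa=\sqrt{\det\nabla^2\sigma}$ of the height function is always
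equal to $\pi$.

Independent random weights are expected to behave very differently.
According to Cardy and Ostlund \cite{CO} and to Toner and DiVincenzo
\cite{TD}, a surface with unit steps in such an environment forms a
glass precisely when $\kappa>\pi$, the ratio $\pi/\kappa$ playing the
role of a reduced temperature $T/T_c$. Periodic tilings thus sit exactly
at the threshold. Zeng, Leath and Hwa \cite{ZLH} predicted that tilings
with independent weights lie on the glassy side at all temperatures,
however weak the disorder. This is supported by replica computations and
by simulations based on domino shuffling \cite{BETZ,PRLSW}. Rigorous
work is recent. Weights that are constant along lines are studied in
\cite{BPZ,MT}, and are believed to belong to another universality class.
For independent weights, the closest work is that of Duits and Van Peski
\cite{DVP}. They found a family of Gamma laws that is stable under
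shuffling, and for these laws they computed the free energy of the Aztec
diamond and showed that it has no phase transition. We know of no
earlier result on the inequality $\kappa>\pi$ for general laws.

In this paper we prove that inequality, at almost every slope, for all
independent and identically distributed energies with finite variance
and entropy. It comes from a general principle which takes the place of
\eqref{eq:KOS} for random weights. Recall that a stationary sequence
with spectral density $\rho$ has entropy at most a constant plus
$\frac12\int\log\rho$, by the formula of Szeg\H{o} and Kolmogorov. We
show that the entropy $\hh$ of a stationary ergodic field of face
weights satisfies
\begin{equation}
  \label{eq:szego}
  \hh\;\leq\;1+\int\log\big(\det\nabla^2\sigma(s)-\pi^2\big)\,ds,
\end{equation}
and that the right hand side is the largest entropy that a surface
tension $\sigma$ allows on a large torus. So \eqref{eq:KOS} cannot hold
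on a set of slopes of positive measure unless $\hh=-\infty$. The
inequality survives at zero temperature, where it shows that the minimal
energy of a tiling has positive curvature as a function of the slope.
By comparison, curvature bounds for general laws have long been a
central difficulty in first passage percolation \cite{ADH}. Our results
concern free energies. We do not prove the further prediction of
\cite{TD} that the height variance grows like the square of a logarithm.

The idea of the proof is to repeat an $n\times n$ sample of the weights
periodically. Then \eqref{eq:KOS} holds, except at $(n-1)^2$ slopes
where $\sigma$ has conical points, one for each hole of the amoeba of
the spectral curve. The areas of these holes are the action variables of
an integrable system, so the set of weights for which many holes are
small has a very small volume. A law of finite entropy cannot live on
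such a set. The holes therefore remain open as $n\to\infty$, and their
areas add up to the excess in \eqref{eq:szego}. The ingredients have a
history. The areas were introduced as coordinates by Kenyon and Okounkov
\cite{KO}, and the integrable system is that of Goncharov and Kenyon
\cite{GK}, solved by Fock \cite{Fock}. That such areas are actions is a
classical principle, which goes back to \cite{FM}. In one dimension,
Kotani's theorem \cite{Kot} and the derivation of sum rules from large
deviations \cite{GNR} are in the same spirit as \eqref{eq:szego}.

The paper is arranged as follows. Section~\ref{sec:defs} introduces
tilings of a torus (Section~\ref{sec:torus}) and random weights
(Section~\ref{sec:random}), and states the main results
(Section~\ref{sec:main}). In Section~\ref{sec:volume} we collect what we
need about spectral curves (Section~\ref{sec:harnack}) and prove the
volume formula (Section~\ref{sec:actions}). Section~\ref{sec:entropy}
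turns it into a statement about entropy: after some preliminaries
(Section~\ref{sec:prelim}), we prove the upper bound
(Section~\ref{sec:upper}) and show that it is attained
(Section~\ref{sec:lower}). Section~\ref{sec:stationary} deals with
stationary weights. Section~\ref{sec:iid} deals with independent
weights, first at the macroscopic level (Section~\ref{sec:macro}) and
then one hole at a time (Section~\ref{sec:micro}). Some open questions
are listed in Section~\ref{sec:conc}.

\section{Tilings with random weights, and the main results}
\label{sec:defs}

\subsection{Tilings of a torus}
\label{sec:torus}

We view domino tilings as perfect matchings of the square grid. We draw
the grid turned by $45^\circ$, so that its faces are centered at the
points of $\Z^2$ (\emph{even} faces) and of $(\Z+\frac12)^2$ (\emph{odd}
faces). A \emph{cell} is a unit square with integer corners. It contains
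the four edges around an odd face. The vertices are the midpoints of the
sides of the cells, black on horizontal sides and white on vertical
ones. We orient each edge $e$ from white to black, and denote by $l(e)$
and $r(e)$ the faces on its left and on its right. Height functions are
defined on faces, with unit steps, relative to a brickwork matching
chosen so that the possible slopes fill the square $N=[0,1]^2$.

For $n\geq2$, let $G_n$ be the quotient of the grid by $n\Z^2$. Given
positive weights $\nu_e$ on its edges, the \emph{face variables} are
\begin{equation}
  \label{eq:xdef}
  x_f=\sum_{e:\,l(e)=f}\log\nu_e-\sum_{e:\,r(e)=f}\log\nu_e .
\end{equation}
A flip at the face $f$ multiplies the weight of a tiling by
$e^{\pm x_f}$. We set $g=(n-1)^2$, and we let $F_n$ be the set of the
$2g$ faces $(a,b)$ and $(a+\frac12,b+\frac12)$ with $1\leq a,b\leq n-1$.
We write $x_{F_n}=(x_f)_{f\in F_n}$.

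For $j\in\{0,\ldots,n\}^2$, let $Z_j$ be the total weight of the
matchings of $G_n$ whose height increases by $j_1$ and $j_2$ around the
two cycles of the torus. The \emph{characteristic polynomial} is the
Kasteleyn determinant $P(z,w)=\sum_j\pm Z_jz^{j_1}w^{j_2}$. Its
\emph{Ronkin function} $R(B)$, $B\in\R^2$, is the mean of $\log|P|$ over
$|z|=e^{B_1}$, $|w|=e^{B_2}$. We put
\begin{equation}
  \label{eq:sigman}
  \sigma_n(s)=\frac1{n^2}\sup_{B\in\R^2}\big(n\,s\cdot B-R(B)\big),
  \qquad s\in N .
\end{equation}
By \cite{KOS}, this continuous convex function is the surface tension of
the periodic extension of the weights to the plane. That is, for
interior $s$, $-\sigma_n(s)$ is the logarithm per cell of the partition
function of a large box with planar boundary heights of slope $s$.

The \emph{Monge--Amp\`ere measure} $\MA(\sigma)$ of a convex function
$\sigma$ gives to a subset of the interior of $N$ the area of its image
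under the subdifferential of $\sigma$. It depends continuously on
$\sigma$, for pointwise convergence of functions and vague convergence
of measures. The Hessian $\nabla^2\sigma$ exists almost everywhere, and
$\det\nabla^2\sigma$ is the density of the absolutely continuous part of
$\MA(\sigma)$. See \cite{Fig,TW}.

\subsection{Random weights}
\label{sec:random}

We call \emph{stationary weights} a family of random positive weights on
the edges of the infinite grid which is stationary and ergodic under
$\Z^2$, with $\E(\log\nu_e)^2<\infty$. The edges contained in $[0,n]^2$
then give weights on $G_n$, hence a random function $\sigma_n$.

\begin{prop}
  \label{prop:exist}
  For stationary weights, $\sigma_n$ converges in probability, at every
  interior point of $N$, to a deterministic bounded convex function
  $\sigma$.
\end{prop}

The proof is a variant of the usual one, and is given in
Section~\ref{sec:stationary}. We call $\sigma$ the \emph{surface
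tension} of the weights. We denote by $H$ the differential entropy of a
random vector, with $H=-\infty$ when there is no density. The
\emph{entropy} of stationary weights is
\[
  \hh=\lim_{n\to\infty}\frac1{n^2}H(x_{F_n})\in[-\infty,\infty),
\]
where the limit exists by subadditivity.

We speak of \emph{independent weights} when $\nu_e=e^{-\beta\xi_e}$,
where $\beta>0$ and the energies $\xi_e$ are independent, with a common
law that has finite variance and entropy $h=H(\xi_e)>-\infty$. The
latter holds for instance if the law has a bounded density. We then
write $\sigma_{n,\beta}$ and $\sigma_\beta$ for $\sigma_n$ and $\sigma$.
Since tilings have entropy at most $\log4$ per cell, $\sigma_{n,\beta}/\beta$
and $\sigma_\beta/\beta$ are within $(\log4)/\beta$ of their limits as
$\beta\to\infty$, which we denote by $\sigma_{n,\infty}$ and
$\sigma_\infty$. Thus $\sigma_\infty(s)$ is the ground state energy per
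cell at slope $s$.

\subsection{Main results}
\label{sec:main}

We begin with the case of independent weights.

\begin{thm}
  \label{thm:iid}
  For independent weights and every $\beta>0$, one has
  $\det\nabla^2\sigma_\beta>\pi^2$ almost everywhere in $N$. More
  precisely,
  \begin{equation}
    \label{eq:iid}
    \int_N\log\big(\det\nabla^2\sigma_\beta-\pi^2\big)\,ds
    \;\geq\;2h+2\log\beta-1 .
  \end{equation}
  For every $\varepsilon>0$ there is a constant $K$, independent of
  $\beta$, such that
  \begin{equation}
    \label{eq:order}
    K^{-1}\beta^2\leq\det\nabla^2\sigma_\beta-\pi^2\leq K\beta^2
  \end{equation}
  outside a set of slopes of area at most $\varepsilon$. At zero
  temperature, $\nabla^2\sigma_\infty$ is positive definite almost
  everywhere, and
  \begin{equation}
    \label{eq:zero}
    \int_N\log\det\nabla^2\sigma_\infty\,ds\;\geq\;2h-1 .
  \end{equation}
\end{thm}

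In terms of $T/T_c=\pi/\kappa$, the bounds \eqref{eq:order} say that
$1-T/T_c$ is of order $\beta^2$ at weak disorder, and that $T/T_c$ is of
order $1/\beta$ at strong disorder. Independence plays no role in the
main inequality.

\begin{thm}
  \label{thm:stationary}
  For stationary weights, one has $\det\nabla^2\sigma\geq\pi^2$ almost
  everywhere, and
  \begin{equation}
    \label{eq:main}
    \hh\;\leq\;\mathcal{S}(\sigma):=
    1+\int_N\log\big(\det\nabla^2\sigma-\pi^2\big)\,ds .
  \end{equation}
\end{thm}

The integral is always well defined in $[-\infty,\infty)$. In
particular, if \eqref{eq:KOS} holds on a set of positive area, then
$\hh=-\infty$. Theorem~\ref{thm:stationary} follows from the first half
of the next statement. The second half shows that the functional
$\mathcal{S}$, including its constant term, is the right one.

\begin{thm}
  \label{thm:szego}
  (a) For each $n$, consider arbitrary random weights on $G_n$. Assume
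  that $\sigma_n$ converges in probability, at every interior point of
  $N$, to a deterministic function $\sigma$, and that the variables
  $\|\sigma_n\|_\infty^2$ are uniformly integrable. Then
  $\MA(\sigma)\geq\pi^2ds$ and
  \begin{equation}
    \label{eq:limsup}
    \limsup_{n\to\infty}\frac1{n^2}H(x_{F_n})\leq\mathcal{S}(\sigma).
  \end{equation}

  (b) Let $\sigma$ be any continuous convex function on $N$ that
  vanishes on the boundary, with $\MA(\sigma)$ finite and
  $\MA(\sigma)\geq\pi^2ds$. Then there exist random weights on the
  graphs $G_n$ which satisfy the assumptions of (a), whose face
  variables have a translation invariant law, and for which
  $n^{-2}H(x_{F_n})\to\mathcal{S}(\sigma)$.
\end{thm}

Our last result describes the free energy at the finest scale, where the
height change $j$ varies by one unit. Consider independent weights. For
$j\in\{1,\ldots,n-1\}^2$, let $J_j$ be $n^2$ times the area of the
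subdifferential of $\sigma_{n,\beta}/\beta$ at $j/n$ (of
$\sigma_{n,\infty}$ if $\beta=\infty$). It measures the set of external
fields for which the slope stays locked at $j/n$. Let also $E_j$ be the
minimum of $\sum_{e\in M}\xi_e$ over the matchings $M$ of $G_n$ with
height change $j$.

\begin{thm}
  \label{thm:micro}
  Consider independent weights, and fix $\beta\in(0,\infty]$ and
  $\varepsilon>0$. There exists $\delta>0$ such that, for $n$ large
  enough and with probability at least $1-\varepsilon$, all but
  $\varepsilon n^2$ of the indices $j$ satisfy
  \begin{equation}
    \label{eq:micro}
    \delta\leq J_j\leq\delta^{-1},\qquad |J_j-J_{j+(1,0)}|\geq\delta,
  \end{equation}
  and
  \begin{equation}
    \label{eq:wall}
    \delta\leq E_{j+k}-2E_j+E_{j-k}\leq\delta^{-1}
    \qquad\text{for }k=(1,0)\text{ and }k=(0,1).
  \end{equation}
\end{thm}

For uniform weights every $J_j$ vanishes. By \eqref{eq:micro}, the
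response of a disordered tiling to an external field is instead erratic
at the smallest scale, however large the system. The quantity in
\eqref{eq:wall} is the energy of two opposite domain walls of length at
least $n$. It neither grows nor decays with $n$, which is the statement
that the stiffness exponent of the glass is $\theta=0$, as assumed in
the physics literature \cite{PRLSW}.

\begin{rem}
  For periodic weights, the graph of the Legendre transform $\sigma^*$
  is the limit shape of the crystal obtained by giving a weight $q\to1$
  to each flip \cite{KOS}. For uniform weights these crystals are the
  pyramid partitions of \cite{BCC}. By \eqref{eq:KOS}, the curved part
  of this graph always lies over a region of area $\pi^2$. In general
  the region where $\nabla^2\sigma^*$ is nondegenerate has area
  $\int_N\det\nabla^2\sigma$. For independent weights this is at least
  $\pi^2+\beta^2e^{2h-1}$, by \eqref{eq:iid} and Jensen's inequality.
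\end{rem}

\section{The fundamental volume formula}
\label{sec:volume}

In this section $n$ is fixed and the weights are deterministic. The face
variables range over the space $\mathcal{X}$ of vectors in $\R^{2n^2}$
with zero sum. We regard $x\in\mathcal{X}$ as a pair of $n\times n$
matrices, one for each parity of faces. These matrices have $4n$ row and
column sums, which satisfy three linear relations. Let $c\in\R^{4n-3}$
list $4n-3$ of them that determine the others. Then $(x_{F_n},c)$ is a
system of linear coordinates on $\mathcal{X}$. We call \emph{leaves} the
affine subspaces on which $c$ is constant.

\subsection{Spectral curves}
\label{sec:harnack}

We use four known facts about the \emph{spectral curve} $P(z,w)=0$ and
its \emph{amoeba}, which is its image under
$(z,w)\mapsto(\log|z|,\log|w|)$.

\smallskip
(A) \emph{Holes} \cite{KOS,MR}. The spectral curve is a Harnack curve.
For each $j\in\{1,\ldots,n-1\}^2$, the complement of the amoeba has at
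most one component on which $\nabla R=j$. It is bounded, and we denote
its area by $I_j\geq0$. On the amoeba $\det\nabla^2R=\pi^{-2}$, and
\begin{equation}
  \label{eq:MA}
  \MA(\sigma_n)=\pi^2ds+\mu_n,\qquad
  \mu_n=\frac1{n^2}\sum_jI_j\,\delta_{j/n}.
\end{equation}
If some $I_j$ vanishes, the curve has a node in $(\mathbb{C}^*)^2$.
Otherwise it is smooth there and has genus $g$, and the boundary of the
$j$-th hole is the image of a real oval $A_j$.

\smallskip
(B) \emph{Zigzag paths} \cite{KO,GK}. Between two consecutive rows or
columns of faces runs a zigzag path, whose weight is the alternating
product of its edge weights. These $4n$ paths form four families, one
for each side of $N$. Up to signs, their weights give the points at
infinity of the curve. Their logarithms are, again up to signs, the
increments of $j\mapsto n^2\sigma_n(j/n)$ between consecutive lattice
points of the boundary, where this function is piecewise affine.

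Each row or column sum of $x$ is a signed sum of the logarithmic weights
of the two adjacent zigzag paths. Two weightings with the same face
variables differ by a gauge transformation and a magnetic field. These
multiply $P$, $z$ and $w$ by constants and add an affine function to
$\sigma_n$. In particular $I=(I_j)$ is a function of $x$. If we choose
the magnetic field so that one given horizontal and one given vertical
zigzag path have weight $1$, then fixing $c$ amounts to fixing the
weights of all zigzag paths.

\smallskip
(C) \emph{Areas as coordinates} (\cite{KO}, and \cite{Ola} for general
Newton polygons). Once the points at infinity are fixed, the areas
$(I_j)$ define a bijection between Harnack curves and $[0,\infty)^g$.

\smallskip
(D) \emph{Fock's weights} \cite{Fock,BCT}. Fix the zigzag weights,
distinct within each family, and a Harnack curve of genus $g$ with the
corresponding points at infinity. Let $\omega_j$ be its holomorphic
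differentials, normalized by $\oint_{A_i}\omega_j=\delta_{ij}$. Let
$\theta$ be its Riemann theta function, which is positive on
$\R^g/\Z^g$. There are constants $\kappa_e>0$ and points
$d(f)\in\R^g/\Z^g$ such that the formula
\begin{equation}
  \label{eq:fock}
  \nu_e=\frac{\kappa_e}{\theta_{l(e)}\theta_{r(e)}},\qquad
  \theta_f=\theta(t+d(f)),
\end{equation}
defines a bijection from $t\in\R^g/\Z^g$ to the gauge classes of
positive weights with these zigzag weights and this spectral curve.
Moreover, for each edge $e$, one has on the curve
\begin{equation}
  \label{eq:edgeform}
  \nu_e\frac{\partial P}{\partial\nu_e}\,\frac{dz}{zw\,\partial_wP}
  =\pm\Big(\omega_e^0+\sum_j\big(\partial_{t_j}\log\theta_{l(e)}
  -\partial_{t_j}\log\theta_{r(e)}\big)\,\omega_j\Big).
\end{equation}
Here the sign does not depend on $e$, and $\omega_e^0$ is a differential
with simple poles at the points at infinity of the two zigzag paths
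through $e$, whose periods along the $A_j$ vanish. Identity
\eqref{eq:edgeform} is the one used in \cite{BCT} to compute edge
probabilities. It results from the expression of the cofactors of the
Kasteleyn matrix by theta functions, together with
\cite[Proposition~2.10]{Fay}.

\subsection{Areas of holes as action variables}
\label{sec:actions}

We need the principle that areas are actions in a global form, and with
its exact constant.

\begin{prop}[Volume formula]
  \label{prop:volume}
  For almost every $c$, and every measurable function $\varphi\geq0$,
  \begin{equation}
    \label{eq:volume}
    \int_{\R^{2g}}\varphi\big(I(x_{F_n},c)\big)\,dx_{F_n}
    =\int_{(0,\infty)^g}\varphi(I)\,dI .
  \end{equation}
\end{prop}

\begin{proof}
  The set of weights for which all $I_j$ are positive is open, and it is
  nonempty by (C) and (D). The weights whose curve is singular in
  $(\mathbb{C}^*)^2$ therefore lie in a proper algebraic subset. We may
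  thus choose $c$, outside a null set, so that the zigzag weights are
  distinct within each family and so that all $I_j$ are positive on an
  open subset $\mathcal{L}$ of full measure of the leaf. The map $I$ is
  smooth on $\mathcal{L}$. By (C) and (D) its image is $(0,\infty)^g$,
  and each of its fibers is parametrized bijectively by
  $t\in\R^g/\Z^g$.

  The leaf is parallel to the space $W$ of pairs of matrices with zero
  row and column sums, which we equip with the Euclidean structure of
  $\R^{2n^2}$. For a function $u$ on faces, set
  \[
    (\mathsf{A}u)_f=\sum_{e:\,l(e)=f}u_{r(e)}-\sum_{e:\,r(e)=f}u_{l(e)}.
  \]
  The operator $\mathsf{A}$ is antisymmetric. Up to a sign which depends
  on the parity of $f$, $(\mathsf{A}u)_f$ is the sum of $u$ over the
  north-east and south-west neighbors of $f$, minus its sum over the two
  others. So $\mathsf{A}$ exchanges the even and odd Fourier modes of
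  frequency $(a,b)$, with a multiplier of modulus
  $4|\sin(\pi a/n)\sin(\pi b/n)|$. Its kernel is therefore $W^\perp$.
  Since $\prod_{a=1}^{n-1}2\sin(\pi a/n)=n$, we get
  \begin{equation}
    \label{eq:detA}
    \det(\mathsf{A}|_W)=n^{4(n-1)}.
  \end{equation}

  We now compute the gradient of $I_j=\pm\oint_{A_j}\log|w|\,d\log|z|$.
  When $P$ varies by $\delta P$, let the points of the oval move by
  $(\delta z,\delta w)$. Both $P_z\,dz+P_w\,dw$ and
  $P_z\,\delta z+P_w\,\delta w+\delta P$ vanish, so that
  \[
    \delta I_j=\pm\oint_{A_j}\Big(\frac{\delta w}w\frac{dz}z
    -\frac{\delta z}z\frac{dw}w\Big)
    =\mp\oint_{A_j}\delta P\,\frac{dz}{zw\,\partial_wP}.
  \]
  By \eqref{eq:edgeform} and \eqref{eq:xdef}, this gives
  \[
    \delta I_j=\pm\sum_e\big(\partial_{t_j}\log\theta_{l(e)}
    -\partial_{t_j}\log\theta_{r(e)}\big)\,\delta\log\nu_e
    =\pm\sum_f\partial_{t_j}\log\theta_f\;\delta x_f .
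  \]
  Hence the gradient $\nabla I_j\in W$ of $I_j$ along the leaf is, up to
  sign, the orthogonal projection of $(\partial_{t_j}\log\theta_f)_f$ on
  $W$. On the other hand, each face lies on the left of two of its edges
  and on the right of the two others. So \eqref{eq:fock} shows that
  $x+\mathsf{A}\log\theta$ does not depend on $t$. We conclude that
  \begin{equation}
    \label{eq:hamilton}
    \frac{\partial x}{\partial t_j}=\pm\mathsf{A}\nabla I_j .
  \end{equation}

  The vectors $\nabla I_j$ are linearly independent. Indeed, by
  \eqref{eq:hamilton}, the integral curves of a nontrivial combination
  $\sum_ja_j\mathsf{A}\nabla I_j$ are the images of straight lines in
  $\R^g/\Z^g$. If the combination vanished at a point, one of these
  images would be a single point, whereas $t\mapsto x$ is injective. We
  may thus apply the coarea formula. The image under $I$ of the
  Euclidean measure of the leaf has density
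  \begin{equation}
    \label{eq:coarea}
    \int_{\R^g/\Z^g}\frac{\big|\bigwedge_j\mathsf{A}\nabla I_j\big|}
    {\big|\bigwedge_j\nabla I_j\big|}\,dt .
  \end{equation}
  Let $L\subset W$ be the span of the $\nabla I_j$. By
  \eqref{eq:hamilton}, $\mathsf{A}$ maps $L$ onto the tangent space of
  the fiber, which is the orthogonal complement of $L$ in $W$. In an
  orthonormal basis adapted to this splitting,
  \[
    \mathsf{A}|_W=\begin{pmatrix}0&-M^{\mathsf T}\\M&*\end{pmatrix}.
  \]
  The integrand in \eqref{eq:coarea} is $|\det M|$, which equals
  $n^{2(n-1)}$ by \eqref{eq:detA}.

  It remains to compare the Euclidean measure with $dx_{F_n}$. Let
  $V\subset\R^n$ be the space of vectors with zero sum. Forgetting one
  coordinate maps $V$ onto $\R^{n-1}$ and multiplies volumes by
  $n^{-1/2}$. As $W$ is the sum of two copies of $V\otimes V$, the map
  $x\mapsto x_{F_n}$ multiplies volumes on $W$ by
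  $(n^{-1/2})^{4(n-1)}=n^{-2(n-1)}$. The two powers of $n$ cancel.
\end{proof}

\begin{ex}
  The constant may be checked by hand for $n=2$ and $c=0$. The even face
  variables are then $\pm u$ and the odd ones are $\pm v$, in
  checkerboard patterns. Listing the $24$ matchings of $G_2$, one finds
  that the unique hole is a translate of
  \[
    \big\{B:\ \cosh(B_1/2)\cosh(B_2/2)<\cosh(u/2)\cosh(v/2)\big\}.
  \]
  The set of parameters $(u',v')$ that give a smaller hole is a copy of
  the hole itself. So $\{I\leq a\}$ has area $a$, in agreement with
  \eqref{eq:volume}.
\end{ex}

\section{Entropy via the holes of the amoeba}
\label{sec:entropy}

In this section we prove Theorem~\ref{thm:szego}. From now on, $C$
denotes constants that do not depend on $n$.

\subsection{Preliminaries}
\label{sec:prelim}

A Monge--Amp\`ere measure may have infinite mass near $\partial N$. We
temper it with the weight
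\[
  m(s)=\big(s_1(1-s_1)s_2(1-s_2)\big)^4 .
\]
At distance at least $\eta$ from $\partial N$, the subgradients of a
convex function $\sigma$ are bounded by $C\|\sigma\|_\infty/\eta$. So
this region has Monge--Amp\`ere measure at most
$C\|\sigma\|_\infty^2/\eta^2$. Summing over dyadic values of the
distance, we get
\begin{equation}
  \label{eq:tail}
  \int_{\mathrm{dist}(s,\partial N)<\eta}m\,d\MA(\sigma)
  \leq C\eta^2\|\sigma\|_\infty^2\qquad(0<\eta\leq1).
\end{equation}
Let $\Lambda$ be the set of functions $\lambda=m\varphi$, where
$\varphi$ is continuous and positive on $N$. By \eqref{eq:tail}, for
$\lambda\in\Lambda$, the integral $\int\lambda\,d\MA(\sigma)$ is
continuous under bounded pointwise convergence of $\sigma$.

\begin{lem}
  \label{lem:var}
  Let $\mu$ be a nonnegative measure on the interior of $N$ with
  $\int m\,d\mu<\infty$, and let $\rho$ be the density of its absolutely
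  continuous part. Then
  \[
    \inf_{\lambda\in\Lambda}\Big(\int\lambda\,d\mu
    -\int_N\log\lambda\,ds\Big)=1+\int_N\log\rho\,ds .
  \]
\end{lem}

\begin{proof}
  Both $m\rho$ and $\log m$ are integrable, so the right hand side is
  defined in $[-\infty,\infty)$. It is a lower bound because
  $\lambda\rho-\log\lambda\geq1+\log\rho$. Conversely, for $K\geq1$, let
  $\varphi_K(s)$ be the minimizer of
  $\varphi\mapsto\varphi\,m(s)\rho(s)-\log\varphi$ on $[1/K,K]$.
  Redefine it as $1/K$ on a null set that carries the singular part of
  $\mu$. We may approximate $\varphi_K$ in $L^1(m\,d\mu+ds)$ by
  continuous functions with values in $[1/K,K]$. The infimum is
  therefore at most
  \[
    \frac1K\int m\,d\mu+\int_N(\varphi_Km\rho-\log\varphi_K)\,ds
    -\int_N\log m\,ds .
  \]
  As $K\to\infty$, the middle integrand decreases to $1+\log(m\rho)$,
  and we conclude by monotone convergence.
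\end{proof}

The volume formula enters as follows. Let $\lambda_j>0$ and $b>0$ be
arbitrary. By Proposition~\ref{prop:volume},
\begin{equation}
  \label{eq:q}
  q(x_{F_n},c)=\prod_j\lambda_je^{-\lambda_jI_j(x_{F_n},c)}\;
  \prod_{i=1}^{4n-3}\frac{e^{-|c_i|/b}}{2b}
\end{equation}
is a probability density on $\R^{2g}\times\R^{4n-3}$. Under this
density, the $I_j$ are independent exponential variables with rates
$\lambda_j$.

\subsection{The upper bound}
\label{sec:upper}

\begin{proof}[Proof of Theorem~\ref{thm:szego}(a)]
  The function $\sigma$ is convex and bounded. By \eqref{eq:MA} and the
  continuity of $\MA$, the measure $\mu=\MA(\sigma)-\pi^2ds$ is
  nonnegative.

  The vector $c$ might be a function of $x_{F_n}$, so we first blur it.
  Let $U$ be uniform on $[0,n^{-6}]^{4n-3}$ and independent of the
  weights. We replace $c$ by $c'=c+U$, and keep $x_{F_n}$. This modifies
  $O(n)$ face variables, each by $O(n^{-5})$. It can be achieved by
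  changing the weights along paths of faces, in such a way that each
  $\log\nu_e$ changes by $O(n^{-4})$. The function $\sigma_n$ then
  changes by $O(n^{-4})$, and the assumptions still hold. In the rest of
  the proof, $\sigma_n$, $\mu_n$ and $I_j$ refer to the new weights.

  Since conditioning on $c$ can only lower the entropy of $c'$, we have
  \[
    H(x_{F_n},c')\geq H(x_{F_n})+H(U)\geq H(x_{F_n})-Cn\log n .
  \]
  Fix $\lambda\in\Lambda$, and take $\lambda_j=\lambda(j/n)$ and $b=n^2$
  in \eqref{eq:q}. By (B) we have $|c_i'|\leq4n^2\|\sigma_n\|_\infty$.
  The Gibbs inequality $H(x_{F_n},c')\leq-\E\log q(x_{F_n},c')$ now gives
  \[
    \frac1{n^2}H(x_{F_n})\leq\E\int\lambda\,d\mu_n
    -\frac1{n^2}\sum_j\log\lambda(j/n)+\frac{C\log n}n .
  \]
  The variable $\int\lambda\,d\mu_n$ tends to $\int\lambda\,d\mu$ in
  probability. By \eqref{eq:tail} it is at most
  $C\|\sigma_n\|_\infty^2$, so its expectation converges too. The
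  Riemann sum tends to $\int_N\log\lambda$, because the singular part
  $\log m$ is a sum of monotone integrable functions of one variable.
  Taking the infimum over $\lambda$, we obtain \eqref{eq:limsup} from
  Lemma~\ref{lem:var}.
\end{proof}

\subsection{Weights of maximal entropy}
\label{sec:lower}

\begin{proof}[Proof of Theorem~\ref{thm:szego}(b)]
  Let $\mu=\MA(\sigma)-\pi^2ds$ and $\rho=\det\nabla^2\sigma-\pi^2$. Put
  $\rho_n=\min(\rho,\sqrt n)$. Divide the interior of $N$ into $g$ equal
  squares $Q_j$, with $j/n\in Q_j$. Let $Y_j$ be independent exponential
  variables of mean $1$, and let $\varphi$ be the joint density of the
  variables
  \[
    g\,(\mu-\rho_nds)(Q_j)+\Big(\frac1n+g\int_{Q_j}\rho_n\,ds\Big)Y_j .
  \]
  We sample $x\in\mathcal{X}$ with density proportional to
  $\varphi(I(x))$, on the set where all row and column sums are at most
  $n^{-3}$ in absolute value. This law is translation invariant. By
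  Proposition~\ref{prop:volume}, the vector $I$ has density $\varphi$,
  and so $x_{F_n}$ has density $\varphi(I(\cdot,c))$ given $c$. Using
  Jensen's inequality, we find
  \[
    H(x_{F_n})\geq H(x_{F_n}\mid c)=H(I)
    \geq g\Big(1+\int_N\log\rho_n\,ds\Big).
  \]
  Hence $\liminf n^{-2}H(x_{F_n})\geq\mathcal{S}(\sigma)$.

  Choose edge weights with face variables $x$, with the magnetic field
  normalized as in (B), and the gauge normalized by $\sigma_n(0,0)=0$.
  All zigzag paths then have logarithmic weight $O(n^{-2})$, so that
  $\sigma_n\to0$ uniformly on $\partial N$. The total mass of $\mu_n$ is
  bounded in $L^2$. Moreover $\mu_n\to\mu$ weakly in probability, since
  the integral of a bounded function against $\mu_n$ has variance
  $O(1/n)$.

  We conclude with three standard facts about the Dirichlet problem for
  the Monge--Amp\`ere equation \cite[Chapter~2]{Fig}. By the comparison
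  principle, $\sigma_n$ is uniformly within $o(1)$ of the convex
  function that vanishes on $\partial N$ and has the same
  Monge--Amp\`ere measure. By stability under weak convergence of the
  measures, that function tends to $\sigma$ in probability. By
  Alexandrov's estimate, its squared supremum norm is at most
  $C(\pi^2+\mu_n(N))$, which is uniformly integrable. The assumptions of
  (a) are thus satisfied, and (a) gives the matching upper bound.
\end{proof}

\section{Stationary weights}
\label{sec:stationary}

For stationary weights we have
\begin{equation}
  \label{eq:apriori}
  \|\sigma_n\|_\infty\leq\log4+\frac1{n^2}\sum_{e\in G_n}|\log\nu_e|,
\end{equation}
and the right hand side converges in $L^2$. So
Theorem~\ref{thm:stationary} follows from Theorem~\ref{thm:szego}(a)
once Proposition~\ref{prop:exist} is established. For this we adapt the
method of Cohn, Kenyon and Propp \cite{CKP}.

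We use Thurston's extension criterion \cite{Thu,CKP}: prescribed heights
on a set of faces extend to a height function as soon as they are
compatible in pairs. If we subtract the linear function $(f_1+f_2)/2$
from the heights, the largest allowed difference between two faces $f$
and $f'$ is $\frac12\|f-f'\|_1+O(1)$.

\begin{proof}[Proof of Proposition~\ref{prop:exist}]
  For each rational interior slope $s$, fix a periodic tiling of slope
  $s$, with height function $h_s$. For a box $Q$ made of cells, let
  $D(Q,s)$ be the logarithm of the total weight, inside $Q$, of the
  height functions that agree with $h_s$ outside the interior of $Q$.
  This quantity is superadditive in $Q$, and stationary under the
  periods of the tiling. By the ergodic theorem of \cite{AK},
  $D(Q,s)/|Q|$ has a limit $p(s)$ in $L^1$ along large squares. As $s$
  is interior, $h_s$ can be joined to any of its translates across a
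  corridor of bounded width. The limit is therefore the same for all
  translates of $h_s$, and it is deterministic by ergodicity. Note that
  $p$ is bounded.

  In the periodic extension of the weights of $G_n$, let us freeze the
  heights to $h_s$ on the boundary of every $n\times n$ period. Each
  period sees one of finitely many translates of $h_s$. This shows that
  $-\sigma_n(s)\geq p(s)-o(1)$ in probability. Since $-\sigma_n$ is
  concave, it is asymptotically at least the concave envelope of $p$ at
  every interior point. By \eqref{eq:sigman} and the bound
  $R(B)\leq\log\sum_jZ_je^{B\cdot j}$, the reverse inequality will
  follow if we prove that, for every $b\in\R^2$,
  \begin{equation}
    \label{eq:free}
    \frac1{n^2}\log\sum_jZ_je^{nb\cdot j}
    \leq\sup_s\big(p(s)+b\cdot s\big)+o(1)\quad\text{in probability.}
  \end{equation}

  Fix a small rational $\delta>0$, and let $\varepsilon=\delta^2/10$.
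  Let $Q$ be a square of large side $\ell$, and let $Q'$ be the
  concentric square of side $(1+2\delta)\ell$, up to rounding. Take
  their center as origin. For $f\in Q$ and $f'\in\partial Q'$, we have
  \[
    \|f-(1-\delta)f'\|_1\leq\|f-f'\|_1-\delta^2\ell+O(1).
  \]
  Indeed, the coordinate normal to the side containing $f'$ gains
  $\delta(\ell/2+\delta\ell)$, and the other one loses at most
  $\delta\ell/2$. Consider a height function that is within
  $\varepsilon\ell$, on $Q$, of an affine function of rational slope
  $s\in N$. By the extension criterion, its restriction to $Q$ extends
  to a height function equal to $h_{s'}$ plus a constant outside $Q'$,
  where $s'=(1-\delta)s+\delta(\frac12,\frac12)$. Hence, with
  probability tending to $1$, these restrictions, taken up to additive
  constants, have total weight at most
  $\exp\big(\ell^2(p(s')+C\delta)\big)$.

  Now let $\phi$ be a Lipschitz function on $[0,1]^2$ with
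  $\nabla\phi\in N$ and $\phi(0)=0$. Divide $[0,1]^2$ into $k^2$ equal
  squares. By Rademacher's theorem, we can choose $k$ so that, on all
  but $\delta k^2$ of them, $\phi$ is within $\varepsilon/(2k)$ of an
  affine function with rational slope in $N$. Consider the matchings of
  $G_n$ whose height function, rescaled by $1/n$, is within
  $\varepsilon/(3k)$ of $\phi$. We bound their weight square by square.
  On the good squares we use the previous paragraph, and on the others
  we use the trivial bound $\exp(Cn^2/k^2)$. The vector $nj$ is the
  integral of the gradient of the height, so it equals the sum of area
  times slope over the good squares, up to $O(\delta n^2)$. With
  probability tending to $1$, these matchings thus contribute at most
  \[
    \exp\Big(n^2\big(\sup_s(p(s)+b\cdot s)+C\delta\big)\Big)
  \]
  to the sum in \eqref{eq:free}, where $C$ may depend on $b$. By
  compactness, finitely many functions $\phi$ account for all the
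  matchings when $n$ is large. Letting $\delta\to0$ gives
  \eqref{eq:free}.
\end{proof}

\section{Independent weights}
\label{sec:iid}

We start with a bound on the entropy. Let $F$ be any proper subset of
the faces of $G_n$. Order its elements by decreasing distance to a fixed
face outside $F$. Each of them then has an edge that borders none of the
earlier ones. Conditioning on all the other edges and using the chain
rule, we get
\begin{equation}
  \label{eq:chain}
  H\big((x_f)_{f\in F}\big)\geq|F|\,(h+\log\beta).
\end{equation}
In particular $\hh\geq2h+2\log\beta$.

\subsection{The surface tension at all temperatures}
\label{sec:macro}

\begin{proof}[Proof of Theorem~\ref{thm:iid}]
  Inequality \eqref{eq:iid} follows from Theorem~\ref{thm:stationary}
  and \eqref{eq:chain}. It forces
  $\rho_\beta=\det\nabla^2\sigma_\beta-\pi^2$ to be positive almost
  everywhere.

  Next, \eqref{eq:iid} implies that
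  $1+\int_N\log\det\nabla^2(\sigma_\beta/\beta)\geq2h$. By
  Lemma~\ref{lem:var}, this means that for every $\lambda\in\Lambda$,
  \[
    \int\lambda\,d\MA(\sigma_\beta/\beta)-\int_N\log\lambda\,ds\geq2h .
  \]
  We let $\beta\to\infty$, and then apply Lemma~\ref{lem:var} to
  $\MA(\sigma_\infty)$. This gives \eqref{eq:zero}. Therefore
  $\det\nabla^2\sigma_\infty>0$ almost everywhere, and the Hessian is
  positive definite there by convexity.

  To prove \eqref{eq:order}, it is enough to show that
  \begin{equation}
    \label{eq:mass}
    \int_Nm\,\rho_\beta\,ds\leq C\beta^2
  \end{equation}
  with $C$ independent of $\beta$. Indeed, the function
  $y=m\rho_\beta/\beta^2$ then satisfies $\int y\leq C$, and
  $\int\log y\geq-C$ by \eqref{eq:iid}. So $\int|\log y|$ is bounded,
  hence so is $\int|\log(\rho_\beta/\beta^2)|$, and \eqref{eq:order} is
  Markov's inequality.

  For $\beta\geq1$, \eqref{eq:mass} follows from \eqref{eq:tail} and
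  \eqref{eq:apriori}. Assume now that $\beta\leq1$. We may suppose that
  $\E\xi_e=0$, since centering the energies adds a constant to
  $\sigma_\beta$. The function $D(Q,s)$ of Section~\ref{sec:stationary}
  has a second derivative between $0$ and $1/4$ in each variable
  $\log\nu_e$. Switching on the independent energies one at a time, we
  see that each of them raises $\E D(Q,s)$ by an amount between $0$ and
  $\beta^2\E\xi_e^2/8$. Hence
  \[
    \|\sigma_\beta-\sigma_0\|_\infty\leq C\beta^2,
  \]
  where $\sigma_0$ is the surface tension for uniform weights, which
  satisfies $\MA(\sigma_0)=\pi^2ds$.

  Write $[u,v]=\frac12(u_{11}v_{22}+u_{22}v_{11})-u_{12}v_{12}$, with
  subscripts denoting derivatives. For $\psi$ smooth with compact
  support in the interior of $N$, two integrations by parts give
  \[
    \int\psi\,d\big(\MA(\sigma_\beta)-\MA(\sigma_0)\big)
    =\int(\sigma_\beta-\sigma_0)\,[\psi,\sigma_\beta+\sigma_0].
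  \]
  This is clear for smooth functions, and extends to convex ones by
  mollification, their second derivatives being measures. We let $\psi$
  increase to $m$, by multiplying $m$ with smooth cutoffs, while keeping
  $|\nabla^2\psi|\leq C\,\mathrm{dist}(s,\partial N)^2$. The second
  derivatives of the bounded convex function $\sigma_\beta+\sigma_0$
  have mass at most $C/\eta$ at distance at least $\eta$ from
  $\partial N$. So the right hand side is at most $C\beta^2$, which
  proves \eqref{eq:mass}.
\end{proof}

\subsection{Individual holes, and domain walls}
\label{sec:micro}

\begin{proof}[Proof of Theorem~\ref{thm:micro}]
  Suppose first that $\beta<\infty$, so that $J_j=I_j/\beta^2$. The
  vector $(x_{F_n},c)$ is obtained from $2n^2-1$ of the face variables
  by an invertible matrix with integer entries. By \eqref{eq:chain},
  \[
    H(x_{F_n},c)\geq(2n^2-1)(h+\log\beta).
  \]
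  Take $\lambda_j=m(j/n)/\beta^2$ and $b=\beta n$ in \eqref{eq:q}. The
  relative entropy of the law of $(x_{F_n},c)$ with respect to $q$ is
  $-H(x_{F_n},c)-\E\log q$. As $2g+4n-3=2n^2-1$, the terms in
  $\log\beta$ cancel, and this is at most
  \[
    -(2n^2-1)h+\sum_j\big(m(j/n)\,\E J_j-\log m(j/n)\big)+Cn\log n .
  \]
  By \eqref{eq:tail} and \eqref{eq:apriori}, the last expression is at
  most $Cn^2$, with a constant that is uniform for $\beta\geq1$. Let
  $\mathbb{Q}$ be the law of independent exponential variables with
  rates $m(j/n)$. Relative entropy decreases under maps, so the law of
  $J$ has relative entropy at most $Cn^2$ with respect to $\mathbb{Q}$.

  The same bound holds for $\beta=\infty$. Indeed, by \eqref{eq:MA} and
  the continuity of $\MA$, the vector $J$ converges to its value at
  $\beta=\infty$ when $\beta\to\infty$ with $n$ fixed, and relative
  entropy is lower semicontinuous. In all cases, the entropy inequality
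  gives, for every event $\mathcal{B}$,
  \begin{equation}
    \label{eq:transfer}
    \mathbb{P}(J\in\mathcal{B})\leq
    \frac{Cn^2+\log2}{\log(1/\mathbb{Q}(\mathcal{B}))}.
  \end{equation}

  Call $j$ \emph{central} if $j/n$ is at distance at least
  $\varepsilon/10$ from $\partial N$. For large $n$, at most
  $\varepsilon n^2/2$ indices are not central. Under $\mathbb{Q}$, a
  central index violates \eqref{eq:micro} with probability at most some
  $\gamma(\delta)$, which tends to $0$ with $\delta$. These events are
  independent for the indices with a given parity of $j_1$. If
  $\mathcal{B}$ is the event that more than $\varepsilon n^2/2$ central
  indices violate \eqref{eq:micro}, then
  \[
    \mathbb{Q}(\mathcal{B})\leq2^{n^2+1}\gamma(\delta)^{\varepsilon n^2/4}.
  \]
  For $\delta$ small, \eqref{eq:transfer} yields
  $\mathbb{P}(J\in\mathcal{B})\leq\varepsilon$. This proves the
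  assertion about \eqref{eq:micro}.

  We turn to \eqref{eq:wall}, for which we take $\beta=\infty$. The
  Ronkin function differs from $\max_j(\log Z_j+B\cdot j)$ by a quantity
  that is bounded in terms of $n$ only. Hence
  $S(j)=n^2\sigma_{n,\infty}(j/n)$ is the convex envelope of
  $j\mapsto E_j$. In particular $S(j)=E_j$ whenever $J_j>0$. Let
  $D_1(j),D_2(j)\geq0$ be the second differences of $S$ at $j$ in the
  two coordinate directions. Their sums along lines telescope, so
  \[
    \sum_{j\text{ central}}\big(D_1(j)+D_2(j)\big)
    \leq Cn^2\|\sigma_{n,\infty}\|_\infty/\varepsilon .
  \]
  By Markov's inequality there is a $K$ such that, with probability at
  least $1-\varepsilon$, all but $\varepsilon n^2$ indices satisfy
  $D_1(j),D_2(j)\leq K$. On the other hand, the subdifferential of $S$
  at $j$ is contained in a rectangle with sides $D_1(j)$ and $D_2(j)$.
  So $J_j\leq D_1(j)D_2(j)$. If moreover $J\geq\delta$ at $j$ and at its
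  four neighbors, then $D_1(j)$ and $D_2(j)$ lie in $[\delta/K,K]$, and
  they are the second differences of $E$. The theorem follows upon
  adjusting $\varepsilon$ and $\delta$.
\end{proof}

\section{Conclusion and discussion}
\label{sec:conc}

We have seen that the Monge--Amp\`ere equation of periodic dimer models
fails at almost every slope as soon as the weights have finite entropy,
and that the size of the failure is governed by a formula of Szeg\H{o}
type. No special form of the law of the weights was needed:
integrability was used only to change variables. We end with some
questions that remain open.

First, the inequality $\kappa>\pi$ is the criterion for the glass phase,
but its best known predicted consequence is a height variance of order
$\log^2n$ \cite{TD,PRLSW}. Our method only excludes events whose
probability is $e^{-Kn^2}$, with $K$ large, for independent hole areas.
This is too crude to capture such fluctuations.

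Second, our bounds hold at almost every slope. For general stationary
weights one should not expect more, in view of
Theorem~\ref{thm:szego}(b). For independent weights we expect the lower
bound in \eqref{eq:order} to hold uniformly on compact sets of interior
slopes. This would imply that $\sigma_\infty$ is strictly convex, which
does not follow from \eqref{eq:zero}.

Third, one may ask which stationary weights achieve equality in
\eqref{eq:main}. They would be the analogues of Gaussian processes in
the classical theory. The Gamma weights of \cite{DVP} are natural
candidates.

Finally, the facts of Section~\ref{sec:harnack} hold for other periodic
bipartite graphs, and the square lattice entered mainly through the
determinant \eqref{eq:detA}. We expect that the same inequality, with
another additive constant, holds for rhombus tilings and for the
periodic members of the family of \cite{BCC} that interpolates between
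rhombi and dominos.

\end{document}
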